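\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}

\def\AA{{\mathbb A}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\Cscr{{\mathcal C}}
\def\Oscr{{\mathcal O}}
\def\g{{\mathfrak g}}
\def\q{{\mathfrak q}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\Tr{\operatorname{Tr}}
\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}
\def\on{\text{ on }}
\def\r{\rightarrow}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{On liftability of finite subschemes of $\AA^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert scheme of points, Witt vectors, commuting matrices,
algebraic $K$-theory}
\subjclass{14C05, 13D10, 19D50}
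\begin{document}
\begin{abstract}
Finite subschemes of the affine plane lift from characteristic $p$ to the
Witt vectors. We show that for odd $p$ this fails in affine $3$-space, and
that no fixed power of $p$ detects the failure: for every $N$ there is a
finite subscheme of $\AA^3_{\FF_p}$ which lifts modulo $p^N$, but not to the
Witt vectors of any perfect field. The obstruction is a secondary class
attached to the trace of the square of the first order obstruction. To see
that it occurs we prove that for $n\ge 2$ every null-homotopic element in
$K_n$ of an artinian local ring is the symbol of a finite flat subscheme
of~$\AA^n$.
\end{abstract}

\maketitle

\section{Introduction}
Let $Z$ be a finite subscheme of $\AA^n$ over a perfect field $k$ of
characteristic~$p$. If $n\le 2$ then $Z$ lifts to the Witt vectors $W(k)$,
since the Hilbert scheme of points is smooth over $\ZZ$ \cite{Fogarty}.
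Hartshorne asked whether $Z$ always lifts to characteristic zero
\cite[p.~148]{Hartshorne}. For modules the analogous problem goes back to
Grothendieck, see \cite{Hochster}.

\medskip

For large $n$ the answer is negative. There is an example with $n=6$ which
does not lift modulo $p^2$ (see \cite{Zdanowicz}), and Langer found examples
which do not lift to a prescribed ramified base \cite{Langer}. Jelisiejew
constructed subschemes of $\AA^{16}$ which have no lifting to characteristic
zero at all, including ones which lift modulo a given power of $p$
\cite{Jelisiejew}. He points out that $n=3$ is special, because the Hilbert
scheme is then a critical locus, and he asks what happens in that case.
Recently De Clercq gave explicit triples of commuting matrices over $\FF_p$
without a commuting lifting to $\ZZ/p^2$ \cite{DeClercq}. So for modules in
three variables the first order obstruction can be non-zero.

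\medskip

In this note we show that in three variables there are obstructions of
arbitrarily high order, and that they occur for subschemes. For $p$ odd and
every $N$ we obtain a finite subscheme of $\AA^3_{\FF_p}$ which lifts to
$\ZZ/p^N$ but not to $W(k)$, whatever $k$ is (Theorem~\ref{main}). To this
end we attach an element of $k$ to three commuting nilpotent matrices over
the Witt vectors of length two. It depends only on their reductions
modulo $p$, and it is zero if they lift to $W(k)$. Algebraic $K$-theory
then yields matrices over $\ZZ/p^N$ for which it is not zero. This part of
the argument is given in Appendices \ref{appA} and~\ref{appB}.

\medskip

We only treat unramified liftings. Whether every finite subscheme of $\AA^3$
lifts to some ramified extension of $W(k)$ is not decided here, and neither
is the case $p=2$. The proof gives no explicit bound on the length of the
examples.

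\section{Acknowledgement}
Several ideas below are borrowed. Traces of obstruction classes, combined
with additivity, are used in \cite{Kaledin}, and for liftings modulo $p^2$
in \cite{VdB}. The spectral sequence in \S\ref{sec-trace} is the one studied
by Evens and Friedlander \cite{EF}. For the relation between commuting
automorphisms and higher $K$-theory see \cite{Grayson2}. The boundary maps in
Appendix~\ref{appA} are those from the proof of the fundamental theorem of
Bass and Quillen \cite{Grayson1}, and the passage from perfect complexes to
cyclic modules follows \cite{RS,Smoke}.

\section{The lifting problem}
Below $p$ is an odd prime and rings are commutative. We write $W_m(k)$ for
$W(k)/p^m$. For standard facts on $K$-theory we refer to \cite{Weibel}.

Let $S$ be a complete noetherian local ring with residue field $k$ of
characteristic~$p$. A finite $\FF_p$-scheme $Z$ \emph{lifts} to $S$ if $Z_k$
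is the special fiber of a flat $S$-scheme. A finite dimensional
$\FF_p[x_1,\ldots,x_n]$-module $M$ \emph{lifts} to $S$ if $M\otimes k$ is the
reduction of an $S[x_1,\ldots,x_n]$-module which is free of finite rank over
$S$. If $Z\subset\AA^n$ lifts then so does the module $\Oscr_Z$: one
completes along the special fiber and lifts the coordinate functions.

The first part of the following question is the unramified form of
Hartshorne's problem for $n=3$. The second part asks if it is at least a
problem of bounded order.
\begin{question}
Does every finite subscheme of $\AA^3_{\FF_p}$ lift to $W(k)$ for some
perfect field $k$? Is there an $N$, depending only on $p$, such that this
holds for the subschemes which lift to $\ZZ/p^N$?
\end{question}
Both answers are negative.
\begin{theorem}
\label{main}
For every $N\ge 2$ there is a closed subscheme
$Z_N\subset\AA^3_{\ZZ/p^N}$, finite and flat over $\ZZ/p^N$ and supported at
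the origin, whose special fiber $Z$ does not lift to $W(k)$ for any perfect
field $k$ of characteristic $p$. More generally, if $(r,p)=1$ then the module
$\Oscr_Z^{\oplus r}$ does not lift to any such $W(k)$.
\end{theorem}

We need some notation. Put
\[
\Lambda=\ZZ[x_1,\ldots,x_n,(1-x_1)^{-1},\ldots,(1-x_n)^{-1}]
\]
and let $\theta\in K_n(\Lambda)$ be the product of the classes
$\{1-x_i\}\in K_1(\Lambda)$. For a local ring $A$ let $\Cscr_n(A)$ be the
category of $\Lambda\otimes A$-modules which are free of finite rank over
$A$. For $M\in\Cscr_n(A)$ the functor $-\otimes_\Lambda M$ sends finitely
generated projective $\Lambda$-modules to finitely generated projective
$A$-modules. The \emph{symbol}
\[
\sigma(M)\in K_n(A)
\]
is by definition the image of $\theta$ under the induced map. It is
compatible with base change and additive (Lemmas \ref{functoriality}
and~\ref{additivity}).

We call $\gamma\in K_n(A)$ \emph{null-homotopic} if there is an
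$\alpha\in K_n(A[T])$ such that $\alpha(0)=0$ and $\alpha(1)=\gamma$. The
following result is proved in Appendix~\ref{appA}.
\begin{theorem}
\label{realization}
Let $A$ be an artinian local ring and $n\ge 2$. Every null-homotopic element
of $K_n(A)$ is of the form $\sigma(\Oscr_Y)$, where $Y\subset\AA^n_A$ is a
closed subscheme, finite and flat over $A$ and supported at the origin.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We use the homomorphisms $\kappa_k:K_3(W_2(k))\r k$ from
Proposition~\ref{kappa} below. Since $\kappa_{\FF_p}\ne 0$,
Proposition~\ref{homotopy}(1) gives a $\gamma\in K_3(\ZZ/p^N)$ whose image
$\bar\gamma\in K_3(\ZZ/p^2)$ satisfies $\kappa_{\FF_p}(\bar\gamma)\ne0$. As
$K_3(\FF_p)$ has order $p^2-1$ \cite{Quillen} we may assume, after
multiplying by $p^2-1$, that $\gamma$ maps to zero in $K_3(\FF_p)$. Then
$\gamma$ is null-homotopic by Proposition~\ref{homotopy}(2).
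Theorem~\ref{realization} yields $Z_N$ with $\sigma(\Oscr_{Z_N})=\gamma$.

Assume that $M=\Oscr_Z^{\oplus r}$ lifts to $W(k)$. We first reduce to the
case that $k$ is finite. Choose integer matrices $X_i$ whose reductions give
the action of $x_i$ on $M$. A lifting amounts to a solution $(Y_1,Y_2,Y_3)$
of the equations
\[
[X_i+pY_i,X_j+pY_j]=0.
\]
These equations are solvable in $W_m(k)$ for all $m$. Writing them in Witt
coordinates and using the Nullstellensatz we see that they are solvable in
$W_m(\bar\FF_p)$ for all $m$. By Greenberg's theorem \cite{Greenberg} a finite
system of polynomial equations over a henselian discrete valuation ring of
characteristic zero is solvable as soon as it is solvable modulo all powers
of the maximal ideal. Applying this to $\bigcup_q W(\FF_q)$ we find a
solution in some $W(\FF_q)$.

So let $k$ be finite and let $M'\in\Cscr_3(W(k))$ be a lifting of $M$. Then
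\[
M_1=\Oscr_{Z_N}^{\oplus r}\otimes_{\ZZ/p^N}W_2(k),\qquad M_2=M'/p^2M'
\]
are two liftings of $M$ to $W_2(k)$. In suitable bases their matrices are
congruent modulo $p$. Hence they are obtained from a single object of
$\Cscr_3(W_2(k)\times_k W_2(k))$ by the two projections. From
Proposition~\ref{kappa}(1),(2) we get
\[
r\,\kappa_{\FF_p}(\bar\gamma)=\kappa_k(\sigma(M_1))=\kappa_k(\sigma(M_2)).
\]
The right hand side is zero, since $\sigma(M')$ is divisible by $p$
(Lemma~\ref{divisibility}). Thus $p$ divides~$r$.
\end{proof}

\begin{remark}
The operators $1-x_i$ on $\Oscr_Z$ define a unipotent representation of
$\ZZ^3$ over $\FF_p$ which lifts to $\ZZ/p^N$ but not to any $W(k)$. It may
also be viewed as a representation of the absolute Galois group
$\hat\ZZ^3$ of $\mathbb{C}((t_1))((t_2))((t_3))$.
\end{remark}

\section{The trace of the obstruction class}
\label{sec-trace}
In this section $k$ is a finite field of characteristic $p$. Put $G=\SL(k)$
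and $G'=\SL(W_2(k))$, where $\SL=\bigcup_m\SL_m$. The kernel of $G'\r G$,
$u\mapsto\bar u$, is identified with $\g=\bigcup_m\mathfrak{sl}_m(k)$ through
$a\mapsto 1+pa$. The group $G$ acts on $\g$ by conjugation.

All cochains are inhomogeneous and normalized, and we use the same letter for
a cochain and its inflation. If $\alpha,\beta$ are $\g$-valued cochains then
$\Tr(\alpha\cup\beta)$ is their cup product for the invariant pairing
$(a,b)\mapsto\Tr(ab)$.

Choose a set theoretic section $s:G\r G'$ with $s(1)=1$ which maps
$\SL_m(k)$ to $\SL_m(W_2(k))$ for all $m$. We do this first for $\FF_p$, and
for general $k$ we extend that choice. Define $o$ and $\xi$ by
\[
s(g)s(h)=(1+p\,o(g,h))\,s(gh),\qquad u=(1+p\,\xi(u))\,s(\bar u).
\]
Then $o$ is a $2$-cocycle on $G$. It is the universal obstruction against
lifting a representation modulo $p^2$. Expanding a product $uv$ we find that
on $G'$
\begin{equation}
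\label{dxi}
d\xi=-o.
\end{equation}

If $A$ is a local ring then $B\SL(A)^+$ is simply connected, with homotopy
groups $K_i(A)$ for $i\ge2$. So the Hurewicz map
\begin{equation}
\label{hurewicz}
K_3(A)\r H_3(\SL(A),\ZZ)
\end{equation}
is surjective. Furthermore the groups $K_i(k)$, $i>0$, are finite of order
prime to $p$ \cite{Quillen}, so that
\begin{equation}
\label{vanishing}
H^i(G,k)=0\qquad\text{for } i>0.
\end{equation}

\begin{lemma}
\label{nonzero}
Assume $k=\FF_p$. Let $E$ be an extension of $G$ by the $G$-module $\g$ and
let $c$ be an $\FF_p$-valued $3$-cocycle on $E$. Assume that $c(u,v,w)$
depends only on $u,\bar v,\bar w$ and that
\[
c(a,v,w)=\Tr(a\,o(\bar v,\bar w))\qquad\text{for } a\in\g.
\]
Then $c$ is not a coboundary.
\end{lemma}
\begin{proof}
Consider the spectral sequence
\[
E_2^{ij}=H^i(G,H^j(\g,\FF_p))\Rightarrow H^{i+j}(E,\FF_p).
\]
By its description in terms of cochains \cite[Ch.~II]{HS}, the hypotheses say
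that $c$ has filtration $\ge 2$ and that its class in
$E_2^{2,1}=H^2(G,\g^\ast)$ is, up to sign, the image $o^\ast$ of $o$ under
the map $\g\r\g^\ast$ given by the trace form. Therefore it suffices to prove
that $E_2^{0,2}=0$ and $o^\ast\ne0$.

The $G$-module $H^2(\g,\FF_p)$ is an extension of $(\wedge^2\g)^\ast$ by
$\g^\ast$. So for the first claim we must show that invariant linear forms
and invariant alternating forms on $\g$ are zero. Such forms are also
invariant under $\GL(\FF_p)$, since we may correct the determinant in a
coordinate which is not used. Let $b$ be an invariant alternating form.
Conjugating by diagonal matrices with entries $\pm1$ we see that
$b(e_{12},-)$ vanishes on diagonal matrices, and on $e_{ij}$ if
$\{i,j\}\ne\{1,2\}$. Conjugating by a transposition gives
$b(e_{12},e_{21})=b(e_{21},e_{12})$, which is therefore zero. Thus
$b(e_{12},-)=0$. As the conjugates of $e_{12}$ span $\g$ we get $b=0$. An
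invariant linear form is zero since $e_{12}$ is conjugate to $-e_{12}$.

For the second claim put $m=p+1$ and let $C\subset\SL_m(\FF_p)$ be the group
of order $p^2$ generated by a unipotent Jordan block. The map
\[
\mathfrak{gl}_m(\FF_p)\r\g:a\mapsto\operatorname{diag}(a,-\Tr a)
\]
is $C$-equivariant. If we identify $\mathfrak{gl}_m(\FF_p)$ with its dual by
the trace form, then the transpose of this map sends $o^\ast|_C$ to the class
of $o|_C$ in $H^2(C,\mathfrak{gl}_m(\FF_p))$. This class is the obstruction
against lifting $C$ to $\GL_m(\ZZ/p^2)$, and it is well known to be non-zero.
Indeed let $1+\nu$ be any lifting of the Jordan block. Then
$p\nu^{p+1}=0$ and $\nu^{2p+2}=0$. Since $p^2\ge 2p+2$ the binomial formula
gives
\[
(1+\nu)^{p^2}=1+\binom{p^2}{p}\nu^p=1+p\nu^p\ne1.\qedhere
\]
\end{proof}

\begin{proposition}
\label{kappa}
There are homomorphisms $\kappa_k:K_3(W_2(k))\r k$ with the following
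properties.
\begin{enumerate}
\item The composition of $\kappa_k$ with $K_3(\ZZ/p^2)\r K_3(W_2(k))$ is
$\kappa_{\FF_p}$.
\item The compositions of $\kappa_k$ with the two projections
\[
K_3(W_2(k)\times_kW_2(k))\r K_3(W_2(k))
\]
are equal.
\item $\kappa_{\FF_p}\ne0$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{vanishing} there is a $3$-cochain $\eta$ on $G$, unique up to a
coboundary, such that $d\eta=\Tr(o\cup o)$. By \eqref{dxi}
\[
c=\Tr(\xi\cup o)+\eta
\]
is a cocycle on $G'$ (this is the usual construction of a Chern--Simons
class). We define $\kappa_k$ by evaluating $c$ on the Hurewicz image. Then
(1) follows from the choice of $s$ and the uniqueness of $\eta$.

We have $\SL(W_2(k)\times_kW_2(k))=G'\times_GG'$. Denote the pullbacks under
the two projections by subscripts. By \eqref{dxi}, $\xi_1-\xi_2$ is a cocycle
and
\[
c_1-c_2=\Tr((\xi_1-\xi_2)\cup o)=d\Tr((\xi_1-\xi_2)\cup\xi_1).
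\]
This proves (2).

Finally let $k=\FF_p$. By Lemma~\ref{nonzero} the class of $c$ is non-zero.
We have $H_2(G',\ZZ)=K_2(\ZZ/p^2)=0$, by Lemma~\ref{K2} and the vanishing of
$K_2(\FF_p)$. So $c$ is non-zero on $H_3(G',\ZZ)$, and (3) follows from the
surjectivity of \eqref{hurewicz}.
\end{proof}

\begin{remark}
The same method gives a finite subscheme of $\AA^3_{\FF_p}$ which does not
lift to $\ZZ/p^2$. For modules such examples are due to De Clercq
\cite{DeClercq}.

Put $A=\FF_p[\epsilon]/(\epsilon^2)$ and write $u\in\SL(A)$ as
$(1+\epsilon\tau(u))\bar u$. Then $\tau$ is a $1$-cocycle and
Lemma~\ref{nonzero} applies to $\Tr(\tau\cup o)$. Since $K_2(A)=0$ \cite{vdK}
we obtain as above a non-zero homomorphism $\lambda:K_3(A)\r\FF_p$. It is
non-zero on the kernel of $K_3(A)\r K_3(\FF_p)$, and the substitution
$\epsilon\mapsto T\epsilon$ shows that this kernel consists of
null-homotopic elements. So Theorem~\ref{realization} gives
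$Y\subset\AA^3_A$ with $\lambda(\sigma(\Oscr_Y))\ne0$. If the special fiber
of $Y$ lifted to $\ZZ/p^2$ then $\sigma(\Oscr_Y)$ would come from $K_3(B)$,
with $B=A\times_{\FF_p}\ZZ/p^2$. This is impossible since on $\SL(B)$ we have
$\Tr(\tau\cup o)=d\Tr(\tau\cup\xi)$.
\end{remark}

\appendix
\section{Symbols of commuting matrices}
\label{appA}
Here we establish the properties of the symbol which were used above and we
prove Theorem~\ref{realization}.

\begin{lemma}[Functoriality]
\label{functoriality}
If $A\r B$ is a homomorphism between local rings and $M\in\Cscr_n(A)$ then
$\sigma(M\otimes_AB)$ is the image of $\sigma(M)$.
\end{lemma}
This is clear from the definition.

\begin{lemma}[Additivity]
\label{additivity}
If $0\r M_1\r M\r M_2\r0$ is exact in $\Cscr_n(A)$ then
$\sigma(M)=\sigma(M_1)+\sigma(M_2)$.
\end{lemma}
\begin{proof}
The three functors $-\otimes_\Lambda M_1$, $-\otimes_\Lambda M$,
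$-\otimes_\Lambda M_2$ form a short exact sequence. Now use Quillen's
additivity theorem.
\end{proof}

\begin{lemma}[Divisibility]
\label{divisibility}
If $k$ is a finite field of characteristic $p$ and $M\in\Cscr_3(W(k))$ then
$\sigma(M)\in pK_3(W(k))$.
\end{lemma}
\begin{proof}
Put $F=W(k)[1/p]$. In the localization sequence
\[
K_3(k)\r K_3(W(k))\r K_3(F)\r K_2(k)=0
\]
the first group has order prime to $p$. Hence $K_3(W(k))/p=K_3(F)/p$ and we
may replace $M$ by $M\otimes F$. By additivity we may then assume that $M$ is
simple, that is, a residue field $L$ of $\Lambda\otimes F$ which is finite
over $F$. In that case $\sigma(M)$ is the transfer of
$\{1-x_1,1-x_2,1-x_3\}\in K_3(L)$. This element comes from the Milnor
$K$-group $K_3^M(L)$, which is divisible since $L$ is a local field
\cite[Example~1.7]{Milnor}.
\end{proof}

For a noetherian scheme $X$ and a closed subset $Y$ let $K_j(X\on Y)$ be the
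$K$-theory of perfect complexes on $X$ with support in $Y$. We use the
following properties from \cite[\S3, \S7]{TT}: the localization sequence,
excision, products (for which the boundary maps are linear up to sign), and
direct images along $X\times\PP^1\r X$, with projection formula and base
change.

Let $T$ be the coordinate on $\AA^1\subset\PP^1$ and put $x=1/T$. Let
$U=\Spec\ZZ[x,(1-x)^{-1}]$ be the complement of the sections $T=0$, $T=1$ in
$\PP^1$. The origin $x=0$ of $U$ is the section $T=\infty$, and we denote it
by $\infty$. By excision we have maps
\[
K_{j+1}(X\times\AA^1\on Y\times\AA^1)\xrightarrow{\ \partial\ }
K_j(X\times U\on Y\times\infty)\xrightarrow{\ \pi_\ast\ }K_j(X\on Y).
\]

\begin{lemma}[Reciprocity]
\label{reciprocity}
For $\alpha\in K_{j+1}(X\times\AA^1\on Y\times\AA^1)$ we have
\[
\alpha(1)-\alpha(0)=\pm\pi_\ast(\{1-x\}\cdot\partial\alpha)
\]
in $K_{j+1}(X\on Y)$.
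\end{lemma}
\begin{proof}
Put $w=1-x=(T-1)/T$. The product $\{w\}\cdot\alpha$ is defined over the
complement of $T=0,1,\infty$. Its three boundaries add up to zero in
$K_{j+1}(X\times\PP^1\on Y\times\PP^1)$, and hence so do their direct images
on $X$.

Along $T=0,1$ the class $\alpha$ is defined. Since $w$ has a simple zero at
$1$ and a simple pole at $0$, the sum of these two boundaries is
$\pm([\Oscr_{T=1}]-[\Oscr_{T=0}])\cdot\alpha$. Its direct image is
$\pm(\alpha(1)-\alpha(0))$. Along $T=\infty$ the class $\{w\}$ is defined, so
the third boundary is $\pm\{w\}\cdot\partial\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realization}]
Put $R=\Lambda\otimes A$, so that $\Spec R=U^n_A$, and let $O\subset U_A^n$
be the origin. Consider the homomorphism
\[
\Sigma:K_0(U^n_A\on O)\r K_n(A):\beta\mapsto\pi_\ast(\theta\cdot\beta).
\]
If $M\in\Cscr_n(A)$ is supported in $O$ then $M$ is perfect over $R$, being
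resolved by the Koszul complex of the operators $x_i\otimes1-1\otimes x_i$ on
$R\otimes_AM$. Multiplication by $[M]$ is induced by tensoring with $M$, so
that $\Sigma[M]=\sigma(M)$.

\medskip

We first show that a null-homotopic element $\gamma$ is in the image of
$\Sigma$. Choose $\alpha\in K_n(A[T])$ with $\alpha(0)=0$, $\alpha(1)=\gamma$
and let $\alpha_0\in K_n(\AA^n_A)$ be its pullback under
$T\mapsto T_1\cdots T_n$. Applying $\partial$ in the variables
$T_1,\ldots,T_i$ we obtain classes
\[
\alpha_i\in K_{n-i}(U^i_A\times\AA^{n-i}\on \infty^i\times\AA^{n-i}).
\]
The class $\alpha_0$ restricts to zero on each hyperplane $T_j=0$. By
naturality of $\partial$ the same holds for $\alpha_i$ if $j>i$. Hence
Lemma~\ref{reciprocity} gives
\[
\alpha_{i-1}|_{T_i=1}=\pm\pi_\ast(\{1-x_i\}\cdot\alpha_i).
\]
Combining these $n$ identities by base change and the projection formula we
find $\gamma=\alpha_0(1,\ldots,1)=\pm\Sigma(\alpha_n)$.

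\medskip

Thus $\gamma=\Sigma[C]$ for a perfect complex $C$ over $R$ with support in
$O$. Next we replace $C$ by a module. Put $\q_a=(x_1^a,\ldots,x_n^a)\subset R$.
Each $R/\q_a^m$ has a finite filtration whose quotients are copies of
$A=R/\q_1$, and $\sigma(A)=\{1,\ldots,1\}=0$. Therefore
\begin{equation}
\label{monomial}
\sigma(R/\q_a^m)=0.
\end{equation}
Assume that the cohomology of $C$ lies in degrees $[b,t]$ with $b<t$. Since
it has finite length and support in $O$ we have
\[
\varinjlim_a\Hom_{D(R)}(R/\q_a[-t],C)=H^t(C).
\]
So there is a map $(R/\q_a)^{\oplus l}[-t]\r C$ which is surjective on $H^t$.
Its cone is perfect, has cohomology in degrees $[b,t-1]$, and by
\eqref{monomial} has the same image under $\Sigma$. Repeating this we arrive
at a shift of a perfect $R$-module $M$ of finite length. As $R$ is flat over
$A$, $M$ has finite projective dimension over the artinian local ring $A$,
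and so it is free over $A$. Hence $\gamma=\pm\sigma(M)$. If the sign is wrong
we replace $M$ by the kernel of a surjection $(R/\q_a)^{\oplus l}\r M$.

\medskip

It remains to make $M$ cyclic. Choose $\q=\q_a$ with $\q M=0$. The
$R/\q$-module $\q^m/\q^{m+1}$ is free of rank $\binom{m+n-1}{n-1}$. Since
$n\ge2$ there is a surjection $\q^m\r M$ for large $m$. Its kernel is an
ideal $I$, and we have an exact sequence
\[
0\r M\r R/I\r R/\q^m\r0.
\]
So $R/I$ is free of finite rank over $A$ and $\sigma(R/I)=\gamma$. As the
$x_i$ are nilpotent in $R/I$, this ring is a quotient of
$A[x_1,\ldots,x_n]$. We take $Y=\Spec R/I$.
\end{proof}

\section{Null-homotopic classes in $K_3(\ZZ/p^N)$}
\label{appB}
The following result supplies the classes to which Theorem~\ref{realization}
was applied.
\begin{proposition}
\label{homotopy}
Let $N\ge2$.
\begin{enumerate}
\item The map $K_3(\ZZ/p^N)\r K_3(\ZZ/p^2)$ is surjective.
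\item Every element in the kernel of $K_3(\ZZ/p^N)\r K_3(\FF_p)$ is
null-homotopic.
\end{enumerate}
\end{proposition}
Both parts depend on the vanishing of a relative $K_2$.
\begin{lemma}
\label{K2}
Let $S$ be a ring in which $p$ is nilpotent and assume that every element of
$S/pS$ is a $p$-th power. Then $K_2(S,p^iS)=0$ for all $i\ge1$.
\end{lemma}
\begin{proof}
Assume $p^mS=0$ with $m>i$ and put $J=p^{m-1}S$. Using the exact sequence
\[
K_2(S,J)\r K_2(S,p^iS)\r K_2(S/J,p^iS/J)
\]
and induction on $m$ it is enough to prove $K_2(S,J)=0$. Note that $J^2=0$
and $pJ=0$.

By \cite{Keune} (see also \cite[Theorem III.5.11.1]{Weibel}) the group
$K_2(S,J)$ is generated by Dennis--Stein symbols $\langle a,b\rangle$ with
$a$ or $b$ in $J$. Written additively they satisfy
\begin{align*}
\langle a,b\rangle&=-\langle b,a\rangle,\\
\langle a,b\rangle+\langle a,c\rangle&=\langle a,b+c-abc\rangle,\\
\langle a,bc\rangle&=\langle ab,c\rangle+\langle ac,b\rangle
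\end{align*}
whenever all terms are defined. Let $j\in J$ and $b,c\in S$. The first two
relations show that $\langle j,b\rangle$ is additive in $j$. So $K_2(S,J)$ is
killed by $p$. The third relation gives
$\langle j,jb\rangle=\langle jb,j\rangle=-\langle j,jb\rangle$, and as $p$ is
odd we find $\langle j,jb\rangle=0$. Hence
\[
\langle j,b\rangle+\langle j,c\rangle=\langle j,b+c-jbc\rangle
=\langle j,b+c\rangle+\langle j,-jbc\rangle=\langle j,b+c\rangle.
\]
From the third relation we also obtain
$\langle j,b^p\rangle=p\langle jb^{p-1},b\rangle=0$. Since every element of
$S$ has the form $b^p+pc$, all generators are zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{homotopy}]
Put $A=\ZZ/p^N$. Part (1) holds since $K_2(A,p^2A)=0$.

For (2) put $P=\bigcup_r A[T^{1/p^r}]$. Sending all $T^{1/p^r}$ to $0$, or all
of them to $1$, defines two maps $P\r A$. Together they give a surjection
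$P\r A\times A$, which splits as a map of $A$-modules. Let $P_0\subset P$ be
the inverse image of the diagonal. We get a Milnor square
\begin{equation}
\label{milnor}
\begin{array}{ccc}
P_0&\longrightarrow&P\\
\downarrow&&\downarrow\\
A&\longrightarrow&A\times A
\end{array}
\end{equation}
of flat $A$-algebras. Its reduction modulo $p$ is a Milnor square of perfect
$\FF_p$-algebras.

We apply the excision theorem of Suslin, in the form given in \cite{Tamme}: a
Milnor square with left hand side $Q\r Q'$ induces a homotopy cartesian
square of non-connective $K$-theory spectra, provided that the multiplication
$Q'\otimes^L_QQ'\r Q'$ is a quasi-isomorphism. For the reduction of
\eqref{milnor} this condition holds because higher Tor's of perfect
$\FF_p$-algebras vanish \cite[Lemma 3.16]{BS}. By flatness it follows that
the cone of $A\otimes^L_{P_0}A\r A$ is killed by $-\otimes^L_A\FF_p$. Since
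$A$ is a finite extension of copies of $\FF_p$ this cone is zero. So the
condition holds for \eqref{milnor} as well.

Comparing the two cartesian squares we obtain an exact sequence
\[
K_3(P,pP)\oplus K_3(A,pA)\r K_3(A,pA)^{\oplus2}\r K_2(P_0,pP_0),
\]
in which the second summand on the left maps to the diagonal. The last group
is zero by Lemma~\ref{K2}. Hence every element of $K_3(A,pA)$ is the
difference of the two evaluations of an element of $K_3(P,pP)$.

So if $\gamma\in K_3(A)$ maps to zero in $K_3(\FF_p)$ then
$\gamma=\alpha(1)-\alpha(0)$ for some $\alpha\in K_3(P)$. As $K$-theory
commutes with filtered colimits, $\alpha$ is defined over one of the
polynomial rings $A[T^{1/p^r}]$. Then $\alpha-\alpha(0)$ is the required
homotopy.
\end{proof}

\end{document}
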